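\documentclass{amsart}
\usepackage{amsmath,amssymb}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\qq{\mathbb{Q}}
\def\pp{\mathbb{P}}
\def\dd{\mathcal{D}}
\def\ee{\mathcal{E}}
\def\iter#1#2{{#1}^{(#2)}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}

\title[Integral Points in Orbits of Rational Maps]{Exceptional Valuations and Integral Points in Orbits of Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Silverman's theorem on integral points and sizes of coordinates in orbits to rational maps, in any dimension, whose dynamical degrees satisfy $\delta_1^2>\delta_2$. The part played by $0$ and $\infty$ for $z\mapsto z^d$ is taken by at most two valuations of the function field, and there are none unless $\delta_1^2$ is algebraic of degree at most the dimension. Along a generic orbit of maximal height growth, local heights are negligible for every divisor that contains no center of these valuations. For an arbitrary divisor, integral points are controlled by the reduced degrees of its preimages, whatever their singularities. These statements hold unconditionally outside a set of iterates of Banach density zero, and Vojta's conjecture makes that set finite. We also determine, unconditionally, the relative growth of all height functions along such an orbit.
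\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be a self-map of a variety over a number field. We write $\iter\phi m$ for its $m$-th iterate and $P_m=\iter\phi m(P)$ for the points in the orbit of $P$. A basic question of arithmetic dynamics is how close the $P_m$ can come to being integral. In dimension one the answer is due to Silverman \cite{Sil}.

\begin{theorem}[Silverman]\label{thm:sil}
Suppose that $\phi\in\qq(z)$ has degree at least $2$ and that $P\in\qq$ has infinite orbit. Write $P_m=a_m/b_m$ in lowest terms. Unless $\iter\phi2$ is a polynomial, $\log|b_m|/\log\max(|a_m|,|b_m|)$ tends to $1$. In particular, only finitely many $P_m$ are integers.
\end{theorem}

Thus the only obstruction comes from the totally ramified fixed points of $\iter\phi2$, and there are at most two of them.

Most work in higher dimension concerns morphisms. Assuming Vojta's conjecture, Yasufuku \cite{Yas} proved that integral points in orbits on $\pp^N$ are Zariski-non-dense when some pullback of the divisor has a large normal-crossings part. Levin--Yasufuku \cite{LY} and Matsuzawa \cite{Mat1}, also conditionally, replaced this hypothesis by conditions on invariant or periodic subvarieties. Unconditionally, and under hypotheses of the same kind, Matsuzawa \cite{Mat2} showed that the iterates with large local height have Banach density zero, and Huang--Xie \cite{HX} excluded long runs of integral points on $\pp^2$.

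Much less is known for maps with indeterminacy, although these include H\'enon maps, Cremona transformations and most rational recurrences. Yasufuku's theorem for rational maps requires the indeterminacy to lie in a hyperplane missed by the orbit, together with an inequality between a normal-crossings part and Lee's $D$-ratio. Matsuzawa \cite{Mat2} treats approximation to points over which all iterates are finite. One difficulty is that the obstruction need not be an invariant subvariety, because subvarieties may be blown up and contracted again and again under iteration.

We identify the obstruction for all maps whose first two dynamical degrees satisfy
\begin{equation}\label{eq:gap}
\delta_1>1\qquad\text{and}\qquad \delta_1^2>\delta_2 ,
\end{equation}
where $\delta_2=0$ in dimension one. The weak inequality $\delta_1^2\ge\delta_2$ always holds. Condition \eqref{eq:gap} is satisfied by the maps of Theorem \ref{thm:sil} and by every birational map of $\pp^2$ with $\delta_1>1$. It fails for morphisms of $\pp^N$ with $N\ge2$, so our results complement those above.

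All orbits are assumed to avoid the indeterminacy locus. An orbit is \emph{generic} if it is infinite and meets every proper closed subset in a finite set. In that case the arithmetic degree $\alpha(P)=\lim h(P_m)^{1/m}$ exists \cite{Mat2}. In the next three theorems, $\phi:\pp^N\dashrightarrow\pp^N$ is a dominant rational map over $\qq$ satisfying \eqref{eq:gap}, and $P\in\pp^N(\qq)$ has a generic orbit with
\begin{equation}\label{eq:alpha}
\alpha(P)>\delta_2/\delta_1 .
\end{equation}
Condition \eqref{eq:alpha} is automatic when $\delta_1>\delta_2$. The dynamical Mordell--Lang conjecture and the Kawaguchi--Silverman conjecture \cite{KS} predict that every Zariski-dense orbit is generic and has $\alpha(P)=\delta_1$.

Let $\mathbf a_m$ be a vector of coprime integer coordinates of $P_m$, with maximum norm $\|\mathbf a_m\|$. Fix a finite set $S$ of places containing $\infty$, and let $|x|'_S$ be the prime-to-$S$ part of an integer $x$. A set of integers has \emph{Banach density zero} if its proportion in an interval tends to $0$ uniformly as the length of the interval grows.

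\begin{theorem}[cf.\ Theorems \ref{thm:two} and \ref{thm:main}]\label{thm:size}
There is a set $\mathcal Z$ of at most two proper subvarieties of $\pp^N$, depending only on $\phi$, with the following property. If a form $F\in\zz[X_0,\dots,X_N]$ is nonzero and vanishes identically on no member of $\mathcal Z$, then for every $\epsilon>0$ the set
\[
\left\{m:\ \frac{\log|F(\mathbf a_m)|'_S}{\log\|\mathbf a_m\|}\le\deg F-\epsilon\right\}
\]
has Banach density zero. Assuming Vojta's conjecture, it is finite. Moreover, $\mathcal Z$ is empty unless $\delta_1^2$ is an algebraic number of degree at most $N$.
\end{theorem}

For $N=1$ Vojta's conjecture is Roth's theorem, and we recover Theorem \ref{thm:sil}. To treat the remaining forms, write $\iter\phi n$ with coprime forms $\Phi_n=(\Phi_{n,0},\dots,\Phi_{n,N})$, and put
\[
\rho(F)=\limsup_{n\to\infty}\frac{\deg(\text{product of the distinct irreducible factors of }F\circ\Phi_n)}{\deg\iter\phi n}.
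\]
Here the reduced part of the pullback takes the place of the normal-crossings part used in \cite{Yas}.

\begin{theorem}[cf.\ Proposition \ref{prop:rho}]\label{thm:int}
For every nonconstant form $F$, both conclusions of Theorem \ref{thm:size} about the displayed set hold with $\rho(F)$ in place of $\deg F$. In particular, if $\rho(F)>0$, then the set of $m$ for which $P_m$ is $S$-integral with respect to $F=0$ has Banach density zero, and is finite assuming Vojta's conjecture.
\end{theorem}

Both results rest on a description of global heights that needs no conjecture.

\begin{theorem}[cf.\ Theorem \ref{thm:heights}]\label{thm:ratio}
For every nonzero rational function $g$ on $\pp^N$ over $\qq$,
\[
\lim_{m\to\infty}\frac{h(g(P_m))}{h(P_m)}=\lim_{n\to\infty}\frac{\deg(g\circ\iter\phi n)}{\deg\iter\phi n}.
\]
\end{theorem}

The idea of the proofs is as follows. At each place, the normalized logarithms of the numbers $g(P_m)$ converge along subsequences to a valuation of the function field. By the general form of Theorem \ref{thm:ratio}, all these valuations are bounded by a single linear functional on divisors. That functional leaves room for only finitely many directions in which a valuation can be large on a given divisor, and this forces periodicity. Vojta's conjecture is used only to bound a log discrepancy. A proof of the conjecture has recently been announced \cite{OAI}; we have not examined it, and we keep the conjecture as an explicit hypothesis.

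The functional, and the asymptotic $\deg\iter\phi n\sim c\,\delta_1^n$, are due to Boucksom--Favre--Jonsson \cite{BFJ} for surfaces and to Dang--Favre \cite{DF} in general. We need an additional volume estimate, which we derive from Siu's inequality in the manner of Xie \cite{Xie}. Invariant valuations, and their use in proving that $\delta_1$ is algebraic, come from the work of Favre--Jonsson \cite{FJ} and Dang--Favre on polynomial maps. The bound of two combines Cartan's Wronskian argument with the filtration method of Corvaja--Zannier and Ru--Vojta (see \cite{RV}).

Section 2 contains background. In Section 3, which is purely geometric, we study the exceptional valuations. In Section 4 we prove the theorems, for any smooth projective variety over a number field. Section 5 gives examples, a weaker result valid without \eqref{eq:gap}, and some open questions.

\section{Background on Valuations and Vojta's Conjecture}

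Let $k$ be a number field, with absolute values $|\cdot|_v$ normalized so that they give the absolute logarithmic height. Let $X$ be a smooth, geometrically irreducible projective variety of dimension $N$ over $k$. Fix a very ample divisor $H$, a corresponding height $h\ge1$, and a dominant rational map $\phi:X\dashrightarrow X$ over $k$.

A \emph{model} is a smooth projective variety $Y$ with a birational morphism to $X$ over $k$. A \emph{pair} $(Y,\Delta)$ is a model with a reduced simple normal-crossings divisor. Let $\dd$ be the space of $\qq$-divisors on all models, each divisor being identified with its pullbacks to higher models. Effectivity, nefness, bigness, volumes and intersection numbers make sense in $\dd$. Pullback $\phi^*$ acts on $\dd$ and preserves the first three. For $L\in\dd$ we put
\[
L_n=(\iter\phi n)^*L,\qquad \deg L=L\cdot H^{N-1}=\sum_\Gamma\ord_\Gamma(L)\deg\Gamma,\qquad d_n=\deg H_n,
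\]
where $\Gamma$ runs over the prime divisors of $X$ itself.

Each $L\in\dd$ has a height $h_L$ and local heights $\lambda_v(L,\cdot)$, defined up to $O(1)$ on the $k$-points of a dense open subset of $X$. On suitable dense open subsets these are linear and functorial in $L$, the height of a big divisor is bounded below, and for $E$ effective and $S$ finite we have
\begin{equation}\label{eq:fmt}
\sum_{v\in S}\lambda_v(E,Q)\le h_E(Q)+O(1).
\end{equation}
By Vojta's conjecture we mean the following statement, which is \cite[Conjecture 3.4.3]{Voj} for the models of $X$.

\begin{conjecture}[Vojta]
For every pair $(Y,\Delta)$, finite set $S$ of places and $\epsilon>0$,
\[
\sum_{v\in S}\lambda_v(\Delta,Q)+h_{K_Y}(Q)\le\epsilon h(Q)+O(1)
\]
for all $Q\in X(k)$ outside a proper closed subset.
\end{conjecture}

A \emph{valuation} is a valuation $\xi:k(X)^*\to\rr$ that vanishes on $k^*$; we allow $\xi=0$. Evaluating $\xi$ on local equations at its center gives a linear map $\xi:\dd\to\rr$, nonnegative on effective divisors. For an effective divisor $D$ on $X$, we have $\xi(D)>0$ exactly when $D$ contains the center of $\xi$ on $X$. We put $(\phi_*\xi)(g)=\xi(g\circ\phi)$, so that $(\phi_*\xi)(L)=\xi(L_1)$. If $\xi\ne0$, then $\phi_*\xi\neq0$.

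Principalization of ideals gives elements $\min(L,L')$ and $\max(L,L')$ of $\dd$, on which every valuation takes the minimum and the maximum of its values on $L,L'$. We also recall that if two nonzero valuations $\xi,\xi'$ are not proportional, then $\xi(g)>0>\xi'(g)$ for some $g$.

We measure a valuation in two ways, by numbers in $[0,\infty]$:
\[
\|\xi\|=\sup_{j\ge1}\ \sup_{G\in|jH|}\frac{\xi(G)}j,\qquad
A(\xi)=\sup_{(Y,\Delta)}\xi(K_{Y/X}+\Delta).
\]
The second is the log discrepancy \cite{JM}. We shall use the logarithmic ramification formula: if $\psi:Y'\to Y$ is a generically finite morphism between pairs with $\psi^{-1}(\Delta)\subset\Delta'$, and $\omega\neq0$ is a rational $N$-form, then
\begin{equation}\label{eq:ram}
\psi^*(\dv_Y\omega+\Delta)\le\dv_{Y'}(\psi^*\omega)+\Delta'.
\end{equation}

\begin{lemma}\label{lem:A}
There is an effective $J\in\dd$ such that, for every valuation $\xi$,
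\[
\|\xi\|\le H^N\cdot A(\xi)\qquad\text{and}\qquad A(\phi_*\xi)\le A(\xi)+\xi(J).
\]
\end{lemma}

\begin{proof}
A divisor $G\in|jH|$ has multiplicity at most $jH^N$ at each geometric point. So its log canonical threshold is at least $1/(jH^N)$ \cite[Proposition 9.5.13]{Laz}. This says that $G\le jH^N(K_{Y/X}+\Delta)$ on a log resolution, which gives the first inequality.

For the second, put $K_X=\dv_X\omega$ and $J=\max(0,\dv_X(\phi^*\omega)-\phi^*K_X)$. Given $(Y,\Delta)$, choose $(Y',\Delta')$ so that $\phi$ lifts to a morphism as in \eqref{eq:ram}. That formula gives $\phi^*(K_{Y/X}+\Delta)\le K_{Y'/X}+\Delta'+J$. Now apply $\xi$.
\end{proof}

The dynamical degrees are $\delta_j=\lim_n(H_n^j\cdot H^{N-j})^{1/n}$. The limits exist, and the ratios $\mu_j=\delta_j/\delta_{j-1}$ are nonincreasing \cite{Dang}. We put $\mu_{N+1}=0$. Xie \cite[Theorem 3.6]{Xie} proved that if $\mu_l>\mu_{l+1}$ and $0<\eta<1$, then
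\begin{equation}\label{eq:xie}
H_{2n}+(\mu_l\mu_{l+1})^nH-(\eta\mu_l)^nH_n\quad\text{is big for all large }n.
\end{equation}
Matsuzawa \cite[\S2]{Mat2} deduced that for a generic orbit, $\alpha(P)$ exists and is one of the $\mu_j$. The next lemma is a variant of his argument.

\begin{lemma}\label{lem:growth}
Let $\mu_{l+1}<a<\mu_l$, and let $n$ be large in terms of $\phi$ and $a$. If $P\in X(k)$ has a generic orbit and $\alpha(P)>a$, then $h(P_{m+n})\ge a^nh(P_m)$ for all large $m$.
\end{lemma}

\begin{proof}
Choose $b<\mu_l$ with $ab>\mu_l\mu_{l+1}$, and $\eta<1$ with $\eta\mu_l>\max(a,b)$. For large $n$ we have \eqref{eq:xie} and $(\eta\mu_l)^n>a^n+b^n+1$. Since the orbit is generic and $h(P_m)\to\infty$,
\[
h(P_{m+2n})+(ab)^nh(P_m)\ge(a^n+b^n)h(P_{m+n})
\]
for all large $m$. That is, $y_m=h(P_{m+n})-a^nh(P_m)$ satisfies $y_{m+n}\ge b^ny_m$. As $\alpha(P)>a$, each residue class modulo $n$ contains arbitrarily large $m$ with $y_m>0$. Hence $y_m>0$ for all large $m$.
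\end{proof}

\section{Exceptional Valuations}

In this section and the next we assume \eqref{eq:gap}. We write $\delta=\delta_1$ and $\mu=\delta_2/\delta_1$, so that $\mu<\delta$.

\begin{proposition}\label{prop:theta}
We have $d_n\sim c\,\delta^n$ for some $c>0$, and for each $L\in\dd$ the limit
\[
\theta(L)=\lim_{n\to\infty}\frac{\deg L_n}{d_n}
\]
exists. Let $\beta\in(\mu,\delta)$ be rational, and put $w_n=N\beta^{n(N-1)}d_n$. Then
\begin{equation}\label{eq:vol}
\vol(L_n+\beta^nH)\ge(\theta(L)-o(1))w_n,\qquad \vol(H_n+\beta^nH)\sim w_n .
\end{equation}
In particular, if $\theta(L)>0$, then $L_n+\beta^nH$ is big for all large $n$.
\end{proposition}

\begin{proof}
First let $L,L'$ be nef and big. For a suitable $C$, the classes $CH-L$, $CL-H$, $CH-L'$ and $CL'-H$ are big, and so are their pullbacks. A big class has nonnegative intersection with a product of nef classes. Therefore $\deg L_n\asymp\deg L'_n\asymp d_n=\delta^ne^{o(n)}$, and for $1\le j\le N-1$,
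\begin{equation}\label{eq:mixed}
L_n^j\cdot L'_n\cdot H^{N-1-j}\ll H_n^{j+1}\cdot H^{N-1-j}\le(\delta\mu^j)^ne^{o(n)}.
\end{equation}
Fix $q\in(\mu/\beta,1)$. Expanding the powers, we get for large $n$
\begin{align*}
(L_n+\beta^nH)^N&\ge N\beta^{n(N-1)}\deg L_n,\\
(L_n+\beta^nH)^{N-1}\cdot L'_n&\le(1+q^n)\beta^{n(N-1)}\deg L'_n .
\end{align*}
Siu's inequality says that $\vol(B-B')\ge B^N-NB^{N-1}\cdot B'$ for nef classes $B,B'$ \cite[Theorem 2.2.15, Example 2.2.33]{Laz}. So for every real $t>0$,
\begin{equation}\label{eq:siu}
\vol(L_n+\beta^nH-tL'_n)\ge N\beta^{n(N-1)}\bigl(\deg L_n-t(1+q^n)\deg L'_n\bigr).
\end{equation}

Put $r_n=\deg L_n/\deg L'_n$, so that $r_n\asymp1$. For $t=(1-q^n)r_n$ the class in \eqref{eq:siu} is big. Pulling it back by $\phi$ and taking degrees gives
\[
\deg L_{n+1}+\beta^nd_1\ge(1-q^n)r_n\deg L'_{n+1}.
\]
Hence $r_{n+1}\ge r_n-O(q_1^n)$ for any $q_1$ with $\max(q,\beta/\delta)<q_1<1$. Exchanging $L$ and $L'$ gives the same inequality for $1/r_n$. Thus $r_n$ converges at a geometric rate to a positive limit. Taking $(L,L')=(H_1,H)$ gives $d_{n+1}/d_n=\delta+O(q_1^n)$, whence $d_n\sim c\,\delta^n$. Taking $L'=H$ shows that $\theta(L)$ exists.

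Every element of $\dd$ is a difference of two nef and big ones. So $\theta$ exists on $\dd$, and \eqref{eq:siu} with $t=1$ gives the inequality in \eqref{eq:vol}. The asymptotic in \eqref{eq:vol} follows by expanding $(H_n+\beta^nH)^N$ and using \eqref{eq:mixed} and $\mu<\beta<\delta$.
\end{proof}

The functional $\theta$ is linear, vanishes on principal divisors, and is nonnegative on effective ones. It satisfies $\theta(H)=1$ and $\theta(L_1)=\delta\theta(L)$. For any model $Y$, the ramification formula gives $\deg (K_Y)_n\le\deg K_X$, so $\theta(K_Y)\le0$. Equivalently,
\begin{equation}\label{eq:K}
\theta(K_{Y/X})\le C_0,\qquad\text{where } C_0=-\theta(K_X).
\end{equation}

\begin{lemma}\label{lem:pull}
There is a constant $\kappa$ with the following property. If $E\in\dd$ is effective and $t>\theta(E)$ is rational, then for all large $n$, every valuation $\xi$ satisfies $\xi(E_n)\le\kappa t\delta^n\|\xi\|$.
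\end{lemma}

\begin{proof}
The class $tH_n-E_n+\beta^nH$ is big for large $n$ by Proposition \ref{prop:theta}, and $(Nd_n+1)H-H_n$ is big by Siu's inequality. So $s_nH-E_n$ is big, where $s_n=t(Nd_n+1)+\beta^n$. Hence $jE_n\le G$ for some $j\geq1$ and some $G\in|js_nH|$, and $\xi(E_n)\le s_n\|\xi\|$. We may take $\kappa=2Nc$.
\end{proof}

We call a linear map $\dd\to\rr$ \emph{dominated} if it is at most $\theta$ on every effective divisor. A dominated valuation has $\|\xi\|\le1$.

\begin{lemma}\label{lem:dom}
\emph{(i)} A finite sum of pairwise non-proportional nonzero dominated valuations is dominated.\\
\emph{(ii)} A dominated valuation $\xi$ has $A(\xi)<\infty$.
\end{lemma}

\begin{proof}
(i) Let the valuations be $\xi_1,\dots,\xi_r$, with $r\ge2$. For $i<j$ choose $g_{ij}$ with $\xi_i(g_{ij})>0>\xi_j(g_{ij})$, and put $g_{ji}=1/g_{ij}$. Let
\[
U^i=\min_{j\ne i}\max(\dv g_{ij},0).
\]
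Then $\xi_i(U^i)>0$, and no valuation is positive on two of the $U^i$. Given an effective $E$, put $E^i=\min(E,MU^i)$, with $M$ so large that $\xi_i(E^i)=\xi_i(E)$ for all $i$. The $E^i$ are effective and have no common components on any model, so $\sum E^i\le E$. Thus $\sum\xi_i(E)\le\sum\theta(E^i)\le\theta(E)$.

(ii) If $\xi=t\ord_\Gamma$ for a prime divisor $\Gamma$ of $X$, then $A(\xi)\le t$. Suppose not, and let $(Y,\Delta)$ be a pair. For each component $\Gamma$ of $\Delta$ that is not exceptional over $X$, choose $g_\Gamma$ with $\ord_\Gamma(g_\Gamma)>0>\xi(g_\Gamma)$. Take a pair $(Y',\Delta')$ above $Y$ on which every $g_\Gamma$ is a morphism to $\pp^1$, and for which $\Delta'$ consists of the strict transforms of these $\Gamma$ and all divisors exceptional over $X$. The center of $\xi$ on $Y'$ lies in the poles of $g_\Gamma$, so it is not on the strict transform of $\Gamma$. Every exceptional divisor occurs in $K_{Y'/X}$. Hence $\xi(\Delta')\le\xi(K_{Y'/X})$, and \eqref{eq:ram} and \eqref{eq:K} give
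\[
\xi(K_{Y/X}+\Delta)\le\xi(K_{Y'/X}+\Delta')\le2\theta(K_{Y'/X})\le2C_0.\qedhere
\]
\end{proof}

\begin{definition}
A nonzero valuation $\xi$ is \emph{exceptional} if $\|\xi\|<\infty$ and there is a period $p\ge1$ such that $\xi(g\circ\iter\phi p)=\delta^p\xi(g)$ for all $g\in k(X)^*$.
\end{definition}

On $\pp^1$ these are the positive multiples of $\ord_x$, where $x$ is a totally ramified fixed point of some iterate.

If $\xi$ is exceptional, then Lemma \ref{lem:pull}, with $n$ a multiple of $p$, gives $\xi(E)\le\kappa\|\xi\|\theta(E)$ for every effective $E$. So $\xi$ has a largest dominated positive multiple. Let $\ee$ be the set of these largest multiples. Each $\xi\in\ee$ satisfies
\begin{equation}\label{eq:norm}
\sup\{\xi(E)/\theta(E):E\text{ effective},\ \theta(E)>0\}=1.
\end{equation}

\begin{theorem}\label{thm:two}
The set $\ee$ has at most two elements, and each of them satisfies $\iter\phi2_*\xi=\delta^2\xi$. If $\ee\neq\emptyset$, then $\delta^2$ is algebraic of degree at most $N$.
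\end{theorem}

\begin{proof}
Suppose that $\xi_1,\xi_2,\xi_3\in\ee$ are distinct. Below, $n$ and $n'$ are common multiples of their periods.

\emph{Step 1: a linear system with much vanishing.} Let $\epsilon=1/100$. By \eqref{eq:norm} there are effective $E^i\in\dd$ with $\theta(E^i)\le1$ and $\xi_i(E^i)\ge1-\epsilon$. Put $\Lambda=H_n+\beta^nH$. If $n$ is large, \eqref{eq:vol} gives
\[
\vol(\Lambda-tE^i_n)\ge(1-t-\epsilon)\vol(\Lambda)\qquad\text{for }t=\tfrac14,\tfrac12,\tfrac34 .
\]
Take $j$ large and divisible. Put $L=j\Lambda$, $V=H^0(L)\subset k(X)$ and $M=\dim V$. Since volumes are limits \cite[Example 11.4.7]{Laz}, the subspace $V^i_t=H^0(L-jtE^i_n)$ has dimension at least $(1-t-2\epsilon)M$. Every nonzero $g\in V^i_t$ satisfies $\xi_i(\dv g+L)\ge jt\delta^n(1-\epsilon)$.

Choose a basis $\mathcal B_i$ of $V$ adapted to the flag $V^i_{3/4}\subset V^i_{1/2}\subset V^i_{1/4}$. Then
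\[
T_i:=\sum_{g\in\mathcal B_i}\xi_i(\dv g+L)\ge j\delta^n(1-\epsilon)\cdot\frac14\sum_t\dim V^i_t\ge j\delta^nM(1-\epsilon)\left(\frac38-2\epsilon\right).
\]
We have $3(1-\epsilon)(\frac38-2\epsilon)>1$ and $\theta(L)=j(\delta^n+\beta^n)$. So if $n$ was chosen large enough,
\begin{equation}\label{eq:toomuch}
T_1+T_2+T_3>M\theta(L).
\end{equation}
We now fix $L$ and the three bases.

\emph{Step 2: the Wronskian.} The field $k(X)$ has a derivation $\partial$ whose field of constants is $k$. Indeed, identify a transcendence basis with $z,e^{z^2},\dots,e^{z^N}\in k((z))$, and extend $d/dz$ to $k(X)$. A constant of this finite extension is algebraic over $k$, so it lies in $k$. Choose an effective divisor $G$ on $X$ that bounds the poles of the vector field $\partial$. By Cramer's rule, its poles on a model $Y$ are bounded by $R=K_{Y/X}+G$.

Write $g'=g\circ\iter\phi{n'}$, and let $W=\det(\partial^ag')$, where $0\le a<M$ and $g\in\mathcal B_i$. This Wronskian is nonzero, and up to a factor in $k^*$ it does not depend on $i$. Choose a pair $(Y,\Delta)$ on which $L_{n'}$ is a divisor, and such that $\Delta$ contains the supports of $R$ and of all $\dv g'$ for $g\in\mathcal B_1\cup\mathcal B_2\cup\mathcal B_3$. Put
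\[
\Psi=\dv W+ML_{n'}+M^2R .
\]

If $\ell$ is a local equation of $L_{n'}$, then $\ell^MW$ is the Wronskian of the regular functions $\ell g'$. Applying $\partial^a$ to a regular function produces poles bounded by $2aR$. Hence $\Psi$ is effective.

Next, $\partial g'/g'$ has poles bounded by $R+\Delta$. When a function has poles only along $\Delta$, applying $\partial$ increases them by at most $R+\Delta$. By induction, $\partial^ag'/g'$ has poles bounded by $a(R+\Delta)$. Therefore
\[
\Psi\ge\sum_{g\in\mathcal B_i}(\dv g'+L_{n'})-M^2\Delta,
\]
and so $\xi_i(\Psi)\ge\delta^{n'}T_i-M^2A(\xi_i)$. By Lemma \ref{lem:dom}(i) and \eqref{eq:K},
\[
\sum_{i=1}^3\bigl(\delta^{n'}T_i-M^2A(\xi_i)\bigr)\le\theta(\Psi)\le\delta^{n'}M\theta(L)+M^2(C_0+\theta(G)).
\]
The $A(\xi_i)$ are finite by Lemma \ref{lem:dom}(ii). Letting $n'\to\infty$ contradicts \eqref{eq:toomuch}. Thus $\#\ee\le2$.

If $\xi$ is dominated, so is $\delta^{-1}\phi_*\xi$. Hence $\phi_*$ permutes the exceptional valuations up to scaling, and $\iter\phi2_*\xi=\tau\xi$ for $\xi\in\ee$, with $\tau>0$. From $\tau^p=\delta^{2p}$ we get $\tau=\delta^2$. Finally, the $\qq$-span of the values of $\xi$ is nonzero, and it has dimension at most $N$, since functions with $\qq$-independent values are algebraically independent. It is stable under multiplication by $\delta^2$, which proves the last assertion.
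\end{proof}

We define
\[
\sigma(L)=\sum_{\xi\in\ee}\xi(L).
\]
This functional is dominated, by Lemma \ref{lem:dom}(i). Conversely, suppose that a finite sum $\sum\xi_i$ of exceptional valuations is dominated. Collecting proportional terms and using the maximality in the definition of $\ee$, we get
\begin{equation}\label{eq:sigma}
\sum_i\xi_i(E)\le\sigma(E)\qquad\text{for all effective }E.
\end{equation}

A \emph{chain} is a sequence $(\xi_j)_{j\ge0}$ of dominated valuations with $\phi_*\xi_{j+1}=\delta\xi_j$. Orbits will give rise to chains, and the next proposition explains why these are exceptional.

\begin{proposition}\label{prop:chain}
Let $(\xi_j)$ be a chain.\\
\emph{(i)} If $\limsup_j\xi_j(E)>0$ for some effective $E$, then every $\xi_j$ is exceptional.\\
\emph{(ii)} If $\sup_jA(\xi_j)<\infty$, then $\xi_0$ is zero or exceptional.
\end{proposition}

\begin{proof}
(i) For some $\eta>0$ there are infinitely many $j$ with $\eta\le\xi_j(E)\le\theta(E)$. By Lemma \ref{lem:dom}(i), these $\xi_j$ fall into at most $\theta(E)/\eta$ proportionality classes. So there are $j_0<j_1<\cdots$ with $\xi_{j_i}=t_i\xi_{j_0}$ and $t_i\asymp1$. Put $\xi=\xi_{j_0}$ and $n_i=j_i-j_0$. Then
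\[
\iter\phi{n_i}_*\xi=t_i^{-1}\delta^{n_i}\xi .
\]
Let $p\ge1$ be minimal such that $\iter\phi p_*\xi=\tau\xi$ for some $\tau>0$. Then $p$ divides each $n_i$, and $(\tau/\delta^p)^{n_i/p}=t_i^{-1}\asymp1$. Thus $\tau=\delta^p$. Every $\xi_j$ is a positive multiple of a forward image of some $\xi_{j_i}$, so it is nonzero and satisfies the same relation. It is dominated, and hence exceptional.

(ii) Let $J$ be as in Lemma \ref{lem:A}. By (i) we may assume that $\xi_j(J)\to0$. That lemma gives
\[
\delta A(\xi_j)\le A(\xi_{j+1})+\xi_{j+1}(J).
\]
Taking upper limits and using $\delta>1$, we find that $A(\xi_j)\to0$. Therefore $\|\xi_j\|\to0$. For every effective $E$, Lemma \ref{lem:pull} now gives $\xi_0(E)=\delta^{-j}\xi_j(E_j)=O(\|\xi_j\|)$. Hence $\xi_0=0$.
\end{proof}

One can bound $\sigma$ without finding $\ee$. For an effective divisor $D$ on $X$ with integer coefficients, let $e_n$ be the sum of $\deg\Gamma$ over the prime divisors $\Gamma$ of $X$ with $\ord_\Gamma(D_n)>0$. Put $\rho(D)=\limsup e_n/d_n$.

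\begin{proposition}\label{prop:rho}
We have $\sigma(D)\le\theta(D)-\rho(D)$.
\end{proposition}

\begin{proof}
Let $j$ be even, and put $G=\min(D_j,\lceil\delta^j\rceil D)$. Every $\xi\in\ee$ has $\xi(G)=\delta^j\xi(D)$, so $\theta(G)\ge\sigma(G)=\delta^j\sigma(D)$.

Suppose that $\Gamma$ occurs in $D_{n+j}$ but not in $D_n$. Then it does not occur in $G_n$, so it occurs in $(D_j-G)_n$. These divisors are effective with integer coefficients, and therefore
\[
e_{n+j}\le\deg D_n+\deg(D_j-G)_n .
\]
Dividing by $d_n$ and letting $n\to\infty$ gives
\[
\delta^j\rho(D)\le\theta(D)+\delta^j\theta(D)-\delta^j\sigma(D).
\]
Now divide by $\delta^j$ and let $j\to\infty$.
\end{proof}

\section{Proofs of the Theorems}

Let $P\in X(k)$ have an infinite orbit, so that $h(P_m)\to\infty$. We call the orbit \emph{fast} if there is an $a>\mu$ such that, for infinitely many $n$, the inequality $h(P_{m+n})\ge a^nh(P_m)$ holds for all large $m$. By Lemma \ref{lem:growth}, a generic orbit with $\alpha(P)>\mu$ is fast. Any orbit with $h(P_m)\asymp\delta^m$ is also fast, whether or not it is generic.

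An infinite set $I$ of indices is \emph{generic} if each proper closed subset of $X$ contains $P_m$ for only finitely many $m\in I$. Since $\phi$ is dominant, translates of a generic set are generic. Since $X$ has only countably many closed subsets over $k$, any set of indices that gives a Zariski-dense set of points contains a generic subset. We ignore indices for which $P_m$ lies in the proper closed set where a given height is undefined.

\begin{theorem}\label{thm:heights}
If the orbit of $P$ is fast and $I$ is generic, then for every $L\in\dd$,
\[
\lim_{m\in I}\frac{h_L(P_m)}{h(P_m)}=\theta(L).
\]
In particular, $h(P_{m+1})/h(P_m)\to\delta$ along $I$.
\end{theorem}

\begin{proof}
Choose rational numbers $t>\theta(L)$ and $\beta\in(\mu,\min(a,\delta))$. Let $n$ be a large integer as in the definition of a fast orbit. By Proposition \ref{prop:theta}, the divisor $tH_n-L_n+\beta^nH$ is big. Evaluating its height at $P_{m-n}$, we get for large $m\in I$
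\[
h_L(P_m)\le t\,h(P_m)+\beta^nh(P_{m-n})+O(1)\le\bigl(t+(\beta/a)^n\bigr)h(P_m)+O(1).
\]
Let $m\to\infty$, then $n\to\infty$ and $t\to\theta(L)$. This bounds the upper limit by $\theta(L)$, and the same bound for $-L$ completes the proof. The last assertion is the case $L=H_1$.
\end{proof}

\begin{lemma}\label{lem:limit}
Suppose that the orbit of $P$ is fast, $I$ is generic, and $S$ is a finite set of places. After replacing $I$ by an infinite subset, there are chains $(\xi_{v,j})_{j\geq0}$ for $v\in S$ such that
\begin{equation}\label{eq:limit}
\xi_{v,j}(L)=\lim_{m\in I}\frac{\lambda_v(L,P_{m-j})}{h(P_{m-j})}\qquad\text{for all }L\in\dd.
\end{equation}
For each $j$, the sum $\sum_{v\in S}\xi_{v,j}$ is dominated.
\end{lemma}

\begin{proof}
Let $g\in k(X)^*$. For large $m\in I$ the value $g(P_{m-j})$ is defined and nonzero, and
\[
\bigl|\log|g(P_{m-j})|_v\bigr|\le h(g(P_{m-j}))\ll h(P_{m-j})
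\]
by Theorem \ref{thm:heights}. As $k(X)$ is countable, a diagonal argument lets us assume that all the limits
\[
\xi_{v,j}(g)=\lim_{m\in I}\frac{-\log|g(P_{m-j})|_v}{h(P_{m-j})}
\]
exist. Since the denominators tend to infinity, $\xi_{v,j}$ vanishes on $k^*$ and satisfies the ultrametric inequality, even when $v$ is archimedean. So it is a valuation. From $h(P_{m-j})/h(P_{m-j-1})\to\delta$ we get $\phi_*\xi_{v,j+1}=\delta\xi_{v,j}$.

If $L$ is very ample on a model and $g_0,\dots,g_r$ is a basis of $H^0(L)$, then $L=\max_i(-\dv g_i)$ and $\lambda_v(L,\cdot)=\max_i\log|g_i|_v+O(1)$. This proves \eqref{eq:limit} for such $L$, and hence for all $L$ by linearity. By \eqref{eq:fmt} and Theorem \ref{thm:heights}, the sum $\sum_v\xi_{v,j}$ is dominated, and so is each term.
\end{proof}

We can now prove the main result, of which Theorems \ref{thm:size} and \ref{thm:int} are special cases.

\begin{theorem}\label{thm:main}
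Let $\phi:X\dashrightarrow X$ satisfy \eqref{eq:gap}, and let $P\in X(k)$ have a fast orbit. For an effective $E\in\dd$, a finite set $S$ of places and $\epsilon>0$, put
\[
\mathcal M=\Bigl\{m:\ \sum_{v\in S}\lambda_v(E,P_m)\ge(\sigma(E)+\epsilon)\,h(P_m)\Bigr\}.
\]
\emph{(i)} If the orbit is generic, then $\mathcal M$ has Banach density zero.\\
\emph{(ii)} Assuming Vojta's conjecture, $\{P_m:m\in\mathcal M\}$ is Zariski-non-dense. In particular, $\mathcal M$ is then finite if the orbit is generic.
\end{theorem}

\begin{proof}
(i) Suppose not. Then for some $\eta>0$, the set $\mathcal M$ has proportion at least $2\eta$ in arbitrarily long intervals. We claim that for each $r$ there are arbitrarily large $m$ such that
\[
\#\bigl(\mathcal M\cap(m-n,m]\bigr)>\eta n\qquad\text{for all }1\le n\le r.
\]
Otherwise, working from right to left, we could cover all but boundedly many elements of any interval by disjoint blocks in which $\mathcal M$ has proportion at most $\eta$. This proves the claim.

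Choose such an $m$ for each $r$, with $m\to\infty$. Pass to a subsequence $I$ along which, for each $j\geq0$, the truth value of ``$m-j\in\mathcal M$'' is eventually constant. By the claim, it is eventually true for infinitely many $j$. The set $I$ is generic, and the chains of Lemma \ref{lem:limit} satisfy
\begin{equation}\label{eq:often}
\sum_{v\in S}\xi_{v,j}(E)\ge\sigma(E)+\epsilon\qquad\text{for infinitely many }j.
\end{equation}
Let $S'$ be the set of $v\in S$ with $\limsup_j\xi_{v,j}(E)>0$. For $v\in S'$, all $\xi_{v,j}$ are exceptional by Proposition \ref{prop:chain}(i). So $\sum_{v\in S'}\xi_{v,j}(E)\le\sigma(E)$ by \eqref{eq:sigma}. The other terms tend to $0$ as $j\to\infty$, which contradicts \eqref{eq:often}.

(ii) Suppose not, and apply Lemma \ref{lem:limit} to a generic set $I\subset\mathcal M$. Then
\begin{equation}\label{eq:once}
\sum_{v\in S}\xi_{v,0}(E)\ge\sigma(E)+\epsilon .
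\end{equation}
Fix $v$, $j$ and a pair $(Y,\Delta)$. Vojta's inequality applies to $P_{m-j}$ for all large $m\in I$. Dividing it by $h(P_{m-j})$ and using Theorem \ref{thm:heights}, we get $\xi_{v,j}(\Delta)+\theta(K_Y)\le0$. As $\xi_{v,j}$ is dominated,
\[
\xi_{v,j}(K_{Y/X}+\Delta)\le\theta(K_{Y/X})-\theta(K_Y)=C_0 .
\]
Thus $A(\xi_{v,j})\le C_0$ for all $j$. By Proposition \ref{prop:chain}(ii), each $\xi_{v,0}$ is zero or exceptional. Now \eqref{eq:sigma} contradicts \eqref{eq:once}.
\end{proof}

The same results apply to heights of subschemes, which measure greatest common divisors. Part (ii) below should be compared with \cite{Mat3}.

\begin{corollary}
Suppose that $P$ has a generic orbit with $\alpha(P)>\mu$, and let $Z\subsetneq X$ be a closed subscheme.\\
\emph{(i)} If $Z$ contains the center of no $\xi\in\ee$, then Vojta's conjecture implies that $\lambda_v(Z,P_m)=o(h(P_m))$ for every place $v$.\\
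\emph{(ii)} If no iterate of $\phi$ maps a prime divisor of $X$ into $Z$, then unconditionally $h_Z(P_m)=o(h(P_m))$.
\end{corollary}

\begin{proof}
On a suitable model the ideal of $Z$ defines an effective divisor $E$ with the same local and global heights. In case (i) we have $\sigma(E)=0$, and Theorem \ref{thm:main} applies. In case (ii) we have $\deg E_n=0$ for all $n\geq1$, and Theorem \ref{thm:heights} applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:size}, \ref{thm:int} and \ref{thm:ratio}]
Take $X=\pp^N$, $k=\qq$, and $H$ a hyperplane. The orbit is fast by \eqref{eq:alpha}. Let $\mathcal Z$ be the set of centers on $\pp^N$ of the elements of $\ee$. Theorem \ref{thm:two} gives the assertions about its size. For the divisor $D$ of $F$ we have $\theta(D)=\deg F$, $\rho(D)=\rho(F)$, and
\[
\log|F(\mathbf a_m)|'_S=\deg F\cdot\log\|\mathbf a_m\|-\sum_{v\in S}\lambda_v(D,P_m)+O(1).
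\]
So Theorem \ref{thm:main} gives the conclusions of Theorem \ref{thm:size} for every $F$, with the constant $\deg F-\sigma(D)$. This constant equals $\deg F$ if $D$ contains no member of $\mathcal Z$, and it is always at least $\rho(F)$ by Proposition \ref{prop:rho}. At $S$-integral points $|F(\mathbf a_m)|'_S$ is bounded, which gives the last sentence of Theorem \ref{thm:int}. Theorem \ref{thm:ratio} is Theorem \ref{thm:heights} for $L=\max(0,-\dv g)$.
\end{proof}

\section{Examples and a Generalization}

\begin{example}
For $N\ge2$, consider Yasufuku's map \cite{Yas}
\[
\phi=[X_0^3:X_1^3:X_1X_2^2:\cdots:X_{N-1}X_N^2].
\]
It is monomial, and its exponent matrix has eigenvalues $3,2,\dots,2$. So $\delta_1=3$ and $\delta_2=6$ by \cite{FW}, and \eqref{eq:gap} holds. On the chart $X_0=1$ it is a dominant homogeneous cubic map. Hence the order of vanishing at the origin and the valuation $-\deg$ are exceptional, and by Theorem \ref{thm:two} there are no others up to scaling. Thus the bound of two is attained, and $\mathcal Z$ consists of the point $[1:0:\cdots:0]$ and the hyperplane $X_0=0$. Yasufuku found a Zariski-dense orbit that is integral with respect to $X_N=0$, and this hyperplane does pass through the exceptional point.
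\end{example}

\begin{example}
The dynamical degree alone may show that $\mathcal Z$ is empty. The recurrence $x_{m+2}=(x_{m+1}+a)/(x_m+b)$ defines a birational map of $\pp^2$, and for very general $(a,b)$ its dynamical degree is the real root of $t^3-t-1$ \cite{BK}. Suppose that $a,b\in\qq$ give this value. Then $\delta_2=1<\delta_1$ and $\delta_1^2$ is cubic, so Theorem \ref{thm:size} applies to every generic orbit and every form $F$. Likewise, the maps of $\pp^2$ with transcendental $\delta_1$ found by Bell--Diller--Jonsson \cite{BDJ} satisfy \eqref{eq:gap}, because $\delta_2$ is an integer, and they have $\mathcal Z=\emptyset$.
\end{example}

\begin{example}
Theorem \ref{thm:ratio} gives information even when the whole orbit is integral. Let $\phi$ be a polynomial map over $\zz$ satisfying \eqref{eq:gap}, and let $P\in\zz^N$ have a generic orbit satisfying \eqref{eq:alpha}. For every nonzero $G\in\zz[x_1,\dots,x_N]$ we obtain, unconditionally,
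\[
\lim_{m\to\infty}\frac{\log|G(P_m)|}{\log\|P_m\|}=\lim_{n\to\infty}\frac{\deg(G\circ\iter\phi n)}{\deg\iter\phi n}.
\]
So at this scale, the only cancellation in the integers $G(P_m)$ is the one already visible in the polynomials $G\circ\iter\phi n$.
\end{example}

\begin{example}
Condition \eqref{eq:gap} cannot simply be dropped. The map $\phi(x,y)=(x^2/y,xy^2)$ has $\delta_1^2=\delta_2=5$. For $P=(2,1)$ we have $P_m=(2^{a_m},2^{b_m})$, where $a_m+ib_m=(2+i)^m$. The orbit is generic by the Mordell--Lang theorem for tori and the Skolem--Mahler--Lech theorem, and $h(P_m)\asymp\delta_1^m$. The arguments of $(2+i)^m$ are dense in the circle. Hence $h(x(P_m))/h(P_m)$ has no limit, and the limit valuations at the archimedean place include a continuum of non-proportional ones.
\end{example}

Without \eqref{eq:gap}, we can still prove finiteness of integral points in general coordinates.

\begin{theorem}
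Let $\phi:\pp^N\dashrightarrow\pp^N$ be any dominant rational map over $k$ with $\delta_1>1$, let $\epsilon>0$, and assume Vojta's conjecture. There is a dense open set of hyperplanes, depending only on $\phi$ and $\epsilon$, such that for every $k$-hyperplane $D$ in this set, every finite $S$, and every $P\in\pp^N(k)$ with generic orbit and $\alpha(P)>1$,
\[
\limsup_{m\to\infty}\frac{\sum_{v\in S}\lambda_v(D,P_m)}{h(P_m)}\le\epsilon .
\]
If $\epsilon<1$, such an orbit contains only finitely many $(S,D)$-integral points.
\end{theorem}

\begin{proof}
Let $l$ be the largest index with $\mu_l>1$, and fix $a\in(1,\mu_l)$. As $\alpha(P)$ is one of the $\mu_j$, it exceeds $a$. Choose $n$ as in Lemma \ref{lem:growth} with $(N+2)a^{-n}\le\epsilon$, and a model $Y$ on which $\iter\phi n$ becomes a morphism to $\pp^N$. By Bertini's theorem, $D_n$ is a smooth divisor on $Y$ for $D$ in a dense open set. On a dense open subset of $Y$ we have $h_{K_Y}\ge-(N+1)h-O(1)$. So for large $m$, Vojta's inequality for $(Y,D_n)$ at $P_{m-n}$ gives
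\[
\sum_{v\in S}\lambda_v(D,P_m)\le(N+2)h(P_{m-n})+O(1)\le\epsilon h(P_m)+O(1).
\]
At integral points the left side is at least $h(P_m)-O(1)$, which proves the last assertion.
\end{proof}

Several questions remain open. The first is whether Theorem \ref{thm:size} holds, with some finite set $\mathcal Z$, for all rational maps with $\delta_1^2=\delta_2>1$. The second is whether the equality $\sigma(D)=\theta(D)$ for an ample divisor $D$ forces the preimages of $D$ in $X$ to have only finitely many components in all, provided that $\phi$ preserves no fibration. The third is whether Theorem \ref{thm:main}(ii) can be proved from the subspace theorem alone.

\begin{thebibliography}{99}

\bibitem{BK} E. Bedford and K. Kim, \emph{Periodicities in linear fractional recurrences: degree growth of birational surface maps}, Michigan Math. J. \textbf{54} (2006).

\bibitem{BDJ} J. Bell, J. Diller, and M. Jonsson, \emph{A transcendental dynamical degree}, Acta Math. \textbf{225} (2020).

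\bibitem{BFJ} S. Boucksom, C. Favre, and M. Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. \textbf{141} (2008).

\bibitem{Dang} N.-B. Dang, \emph{Degrees of iterates of rational maps on normal projective varieties}, Proc. Lond. Math. Soc. \textbf{121} (2020).

\bibitem{DF} N.-B. Dang and C. Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. \textbf{194} (2021).

\bibitem{FJ} C. Favre and M. Jonsson, \emph{Eigenvaluations}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007).

\bibitem{FW} C. Favre and E. Wulcan, \emph{Degree growth of monomial maps and McMullen's polytope algebra}, Indiana Univ. Math. J. \textbf{61} (2012).

\bibitem{HX} K. Huang and J. Xie, \emph{Integral points on the orbits for endomorphisms of projective spaces}, arXiv:2612.23912.

\bibitem{JM} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).

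\bibitem{KS} S. Kawaguchi and J. H. Silverman, \emph{On the dynamical and arithmetic degrees of rational self-maps of algebraic varieties}, J. Reine Angew. Math. \textbf{713} (2016).

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{LY} A. Levin and Y. Yasufuku, \emph{Integral points and orbits of endomorphisms on the projective plane}, Trans. Amer. Math. Soc. \textbf{371} (2019).

\bibitem{Mat1} Y. Matsuzawa, \emph{Growth of local height functions along orbits of self-morphisms on projective varieties}, Int. Math. Res. Not. (2023), no. 4.

\bibitem{Mat2} Y. Matsuzawa, \emph{Existence of arithmetic degrees for generic orbits and dynamical Lang--Siegel problem}, arXiv:2407.03097.

\bibitem{Mat3} Y. Matsuzawa, \emph{Growth of generalized greatest common divisors along orbits of self-rational maps on projective varieties}, arXiv:2507.05027.

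\bibitem{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, December 2026.

\bibitem{RV} M. Ru and P. Vojta, \emph{A birational Nevanlinna constant and its consequences}, Amer. J. Math. \textbf{142} (2020).

\bibitem{Sil} J. H. Silverman, \emph{Integer points, Diophantine approximation, and iteration of rational maps}, Duke Math. J. \textbf{71} (1993).

\bibitem{Voj} P. Vojta, \emph{Diophantine approximations and value distribution theory}, Lecture Notes in Math. 1239, Springer, 1987.

\bibitem{Xie} J. Xie, \emph{Algebraic dynamics and recursive inequalities}, arXiv:2402.12678.

\bibitem{Yas} Y. Yasufuku, \emph{Integral points and relative sizes of coordinates of orbits in $\pp^N$}, Math. Z. \textbf{279} (2015).

\end{thebibliography}

\end{document}
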